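\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\sd}{{\mathsf d}}
\newcommand{\se}{{\mathsf e}}
\newcommand{\sff}{{\mathsf f}}
\newcommand{\bit}{{\mathsf b}}
\newcommand{\bp}{{\mathbf p}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\wt}{\widetilde}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\numberwithin{equation}{section}

\title[A Lusin theorem for length minimizers]{A Lusin theorem for length minimizers in stratified groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n$ we find a Carnot group in which length minimizers are universal in measure: any smooth curve in $\R^n$ agrees, outside a set of arbitrarily small measure, with the projection of a minimizer. In particular, a minimizer need not be covered, up to a set of length zero, by countably many smooth curves.
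\end{abstract}

\maketitle

\section{Introduction}

In suitable stratified nilpotent Lie groups, we construct length minimizing curves whose projection to $\R^n$ is prescribed arbitrarily on a set of times of almost full measure.

Let $G$ be the free Carnot group of rank $r$ and step $s$, with Lie algebra $\mathfrak g_1\oplus\cdots\oplus\mathfrak g_s$. We identify $\mathfrak g_1$ and $G/[G,G]$ with the Euclidean space $\R^r$. A Lipschitz curve in $G$ is horizontal if it is tangent to the left invariant distribution defined by $\mathfrak g_1$, and its length is that of its image in $\R^r$. It is a \emph{length minimizer} if no shorter horizontal curve has the same end-points. A \emph{horizontal projection} $\pi:G\to\R^n$ is the homomorphism given by $n$ of the $r$ coordinates of $G/[G,G]$.

\begin{teo}\label{main}
There is an absolute constant $k$ with the following property. For every $n\geq1$ there are a free Carnot group $G$ and a horizontal projection $\pi:G\to\R^n$ such that, for any $g\in C^k([0,1];\R^n)$ and any $\varepsilon>0$, some length minimizer $\gamma:[0,1]\to G$ with constant speed satisfies
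\[
 \big|\{t\in[0,1]:\pi(\gamma(t))\neq g(t)\}\big|<\varepsilon .
\]
\end{teo}

The group depends neither on $g$ nor on $\varepsilon$. Since minimizers lift to minimizers, any larger rank and step work as well. The proof gives $k=2\cdot10^6+2$; no attempt is made to optimize $k$, $r$, or $s$.

The motivation is the regularity problem for sub-Riemannian geodesics. A minimizer is a normal or an abnormal extremal. In Carnot groups, normal extremals solve an analytic differential equation. Abnormal extremals were characterized by Le Donne, Leonardi, Monti, and Vittone \cite{LLMV1,LLMV2} as the horizontal curves lying in the zero sets of certain extremal polynomials. One would like to know what these equations, together with minimality, say about the local shape of the curve.

Minimizers have no corners \cite{LM,HL}, they have a tangent line at each point \cite{MPV}, and their controls are H\"older continuous in an integral sense \cite{LZ}. Sussmann \cite{S} proved that, in any real-analytic structure, a minimizer with constant speed is analytic on an open dense set of times. On the other hand, a nonsmooth minimizer was found in \cite{CJ}, interior singularities and examples in Carnot groups in \cite{RSS}, and minimizers that are not $C^2$ in \cite{CLN}. These examples are analytic outside a finite set. They are compatible with the expectation that a minimizer is governed at almost every time by one of countably many analytic equations.

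Theorem \ref{main} shows that this expectation is wrong. The projection of a minimizer can solve any differential equation, or none, on most of its domain. Not even the weakest form of smoothness almost everywhere survives.

\begin{teo}\label{unrect}
There is a Carnot group $G$ such that, for any $\varepsilon>0$, some nonconstant length minimizer $\gamma:[0,1]\to G$ with constant speed has the following property. For every sequence of $C^\infty$ curves $c_i:\R\to G$,
\[
 \Big|\Big\{t\in[0,1]:\gamma(t)\in\bigcup_i c_i(\R)\Big\}\Big|<\varepsilon .
\]
\end{teo}

Minimizers are thus rigid in the sense of category, by Sussmann's theorem, and flexible in the sense of measure. The exceptional set in Theorem \ref{main} cannot be removed: if $g$ is nowhere analytic, it is dense. The statement has the form of Alberti's theorem on gradients \cite{A}. The closest earlier result on prescribed projections is due to Hakavuori \cite{H}, who lifted trajectories of polynomial differential equations to abnormal extremals. There the curves come in finite dimensional families, and minimality is not asserted.

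Our minimizers are graphs $(t,y(t),z^{(m)}(t))$ in $\R^r$. The curve $y$ has constant speed, and $n$ of its components follow $g$. The function $z$ is a sum of small bumps filling a dense set of small measure. Each bump carries a constant vector of fixed norm, so the length of the graph depends neither on these vectors nor on $g$. Finitely many coordinates of the end-point force any competitor to reproduce the bumps, to move with the right speed on them, and to pass a test comparing the two ends of each interval in a nested family. The numbers needed at different scales are stored in different digits of one iterated integral. The tests show that the competitor is weakly close to some graph of the same kind. This graph is in general not the given one, but it has the same length.

Squared constraints and the estimate \eqref{peak} go back to Liu and Sussmann \cite{LS} and are central in \cite{CJ,RSS,CLN}. Calibrations depending on the competitor are used in \cite{CLN}, where the use of iterated primitives of a constraint is also announced. Polynomial differential systems have long been known to be able to imitate arbitrary functions approximately, see \cite{R,BP}.

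In Section \ref{s2}, we prove three general estimates for competitors. In Section \ref{s3}, we define the bumps and show that a polynomial system determines them in a stable way. The curves are constructed in Section \ref{s4}, and their minimality is proved in Section \ref{s5}. Section \ref{s6} contains the proofs of Theorems \ref{main} and \ref{unrect}.

\section{Polynomial functionals and competitors}\label{s2}

We fix $n$ and let
\[
 m=2\cdot10^6,\qquad N=4m,\qquad A=6N+3,\qquad \kappa=240000 .
\]
The letter $C$ and the symbol $O$ refer to constants depending only on $n$.

A horizontal curve in $G$ starting from the identity is the lift of a Lipschitz curve $\eta$ in $\R^r$ with $\eta(0)=0$. A \emph{polynomial functional} assigns to each such $\eta$ a function on its domain, and is obtained from constants by finitely many sums, products, and integrations $F\mapsto\int_0^{\cdot}F\,d\eta_i$. Degrees add in products and increase by one in integrations. Integrating by parts, a functional of degree at most $s$ is a linear combination of iterated integrals of $\eta$ of order at most $s$. These iterated integrals are functions of the end-point of the lift to $G$, see \cite{C}. Hence the same is true of the final value of the functional. A \emph{polynomial form} is an expression $\sum_iF_i\,d\eta_i$ with polynomial functionals $F_i$. Vector valued functionals and forms are treated componentwise.

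We will use finitely many functionals, with degrees and coefficients bounded in terms of $n$. \emph{The step $s$ is chosen larger than all their degrees.} Along curves with unit speed and length at most $2$, they are bounded by $C$ and are $C$-Lipschitz.

We write $\eta=(X,Y,Z_m)\in\R\times\R^{n+1}\times\R^{r-n-2}$ and let
\[
 Z_i=\int_0^{\cdot}Z_{i+1}\,dX,\qquad i=m-1,\ldots,0 .
\]
A \emph{model curve} is a curve of length $L\leq2$ of the form
\begin{equation}\label{model}
 \eta_0(t)=(t,y(t),z^{(m)}(t)),\qquad t\in[0,1],
\end{equation}
where $y\in C^1$, $y(0)=0$, and $z\in C^{2m+2}(\R)$ is supported in $[0,1]$. Along $\eta_0$ we have $Z_i=z^{(i)}$. A \emph{competitor} is a curve $\eta:[0,L']\to\R^r$ with unit speed and $L'\leq L$, whose lift has the same end-point as the lift of $\eta_0$. We let
\[
 B=\big|\{\tau\in[0,L']:\dot X(\tau)\leq 1/2\}\big|
\]
and we assume $B\leq1$. Then
\begin{equation}\label{back}
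 X(\tau)-X(\tau')\leq B\quad\text{for }\tau\leq\tau',\qquad -B\leq X\leq 1+B .
\end{equation}
Unless otherwise stated, integrals of forms are taken along the whole competitor. Notice that $\int\varphi(X)\,dX=\int_0^1\varphi\,dt$.

\begin{lemma}\label{weak}
Let $\omega$ be a polynomial form vanishing along $\eta_0$. For any $\varphi\in C^m([-1,2])$ we have
\[
 \Big|\int\varphi(X)\,\omega\Big|\leq CB^m\|\varphi\|_{C^m}.
\]
\end{lemma}

\begin{proof}
Let $F_0=\int_0^\cdot\omega$ and $F_{i+1}=\int_0^\cdot F_i\,dX$. These functionals vanish along $\eta_0$. Thus, along the competitor, $F_i(L')=0$ and $\int F_i^2\,dX=0$ for $i<m$. Let $M$ be the maximum of $|F_i|$ and $\Lambda_i$ its Lipschitz constant. If $M>0$, then $F_i(0)=0$ gives $\int F_i^2\,d\tau\geq M^3/(3\Lambda_i)$, and so
\begin{equation}\label{peak}
 0=\int F_i^2\dot X\,d\tau\geq\frac{M^3}{6\Lambda_i}-\frac32M^2B .
\end{equation}
Hence $\max|F_i|\leq9\Lambda_iB$. Since $\Lambda_0\leq C$ and $\Lambda_{i+1}\leq\max|F_i|$, we obtain $|F_{m-1}|\leq CB^m$. Finally, $m$ integrations by parts give
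\[
 \int\varphi(X)\,\omega=(-1)^m\int\varphi^{(m)}(X)F_{m-1}\,dX. \qedhere
\]
\end{proof}

\begin{lemma}\label{smooth}
There is a function $\zeta$ on $[-1,2]$ with $\|\zeta\|_{C^2}\leq C$ such that
\[
 |\zeta(X)-Z_0|+|\zeta'(X)-Z_1|\leq CB^{m-2}\quad\text{on }[0,L'],
\]
and $|\zeta|\leq CB^{m-2}$ on $[-B,0]\cup[1,1+B]$. For any fixed polynomial $P$,
\begin{equation}\label{moments}
 \int_0^1P(t,\zeta,\zeta')\,dt=\int_0^1P(t,z,z')\,dt+O(B^{m-2}).
\end{equation}
\end{lemma}

\begin{proof}
We let
\[
 \zeta(t)=\int_0^{L'}\frac{(t-X)_+^{m-1}}{(m-1)!}\,Z_m\,dX .
\]
For $t=X(\tau)$, the value $Z_0(\tau)$ is given by the same integral, restricted to $[0,\tau]$ and without the positive part. By \eqref{back}, the two integrands differ only where $|t-X|\leq B$. The same holds for $\zeta'$ and $Z_1$, and this proves the first estimate.

For $t\leq0$ we have $(t-X)_+\leq B$. For $t\geq1$, removing the positive part changes $\zeta(t)$ by $O(B^{m-1})$ and gives $\sum_{i<m}Z_i(L')(t-1)^i/i!=0$. This proves the second estimate.

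The left hand side of \eqref{moments} is $\int P(X,\zeta(X),\zeta'(X))\,dX$. It differs by $O(B^{m-2})$ from $\int P(X,Z_0,Z_1)\,dX$, which has the same value along $\eta$ and $\eta_0$.
\end{proof}

\begin{lemma}\label{calib}
Let $\bp:[-1,2]\to\R^{r-1}$ be continuous with $|\bp|\leq1/4$, and let $\sigma=(1+|\bp|^2)^{1/2}$. Then
\[
 L'\geq\int_0^1\sigma\,dt+\frac B4+\int\frac{\bp(X)}{\sigma(X)}\cdot\big(d(Y,Z_m)-\bp(X)\,dX\big).
\]
\end{lemma}

\begin{proof}
The scalar product of $\dot\eta$ with the unit vector $(1,\bp(X))/\sigma(X)$ is at most $1$, and is at most $3/4$ where $\dot X\leq1/2$. Its integral is the sum of the two integrals in the statement.
\end{proof}

\section{A stable system of polynomial equations}\label{s3}

Let $q_1\geq4$ be an integer, large in terms of $n$. None of our constants depends on $q_1$. We let
\[
 q_{j+1}=q_j^4,\qquad \ell_j=1/q_j,\qquad \xi=\sum_{j\geq1}\ell_j .
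\]

\begin{lemma}\label{levels}
If $q=q_j$, the distance from $q\xi$ to $\Z$ is at most $2q^{-3}$. Conversely, if $q\geq q_1$ is an integer and $|q\xi-p|\leq3q^{-3}$ for some $p\in\Z$, then $q=q_j$ for some $j$.
\end{lemma}

\begin{proof}
Write $\ell_1+\cdots+\ell_j=p_j/q_j$. This fraction is in lowest terms, because $p_j\equiv1$ modulo $q_1$, and $q_j^{-4}\leq\xi-p_j/q_j\leq2q_j^{-4}$. The first claim follows.

Let $q_j\leq q<q_{j+1}$. If $p/q=p_j/q_j$, then $q$ is a multiple of $q_j$ and $q_j^{-4}\leq3q^{-4}$, so $q=q_j$. Otherwise $1/(qq_j)\leq5q_j^{-4}$, that is, $q\geq q_j^3/5$. Since $p/q\neq p_{j+1}/q_{j+1}$, we also have $1/(qq_{j+1})\leq5q^{-4}$, that is, $q^3\leq5q_j^4$. The two inequalities are incompatible.
\end{proof}

Let $q=q_j$, $\ell=\ell_j$, and $w=\ell^3$. A \emph{cell} of level $j$ is an interval $I=[c,c+\ell]\subset[0,1]$ with $c=p\ell$, $p\in\Z$. Its \emph{ticks} are the intervals
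\[
 J=[a,a+w],\quad a=c+iw,\qquad 0\leq i\leq q-1\ \text{ or }\ q^2-q\leq i\leq q^2-1 .
\]
The first $q$ ticks form the \emph{left slot} of $I$, and the last $q$ form its \emph{right slot}. The closed interval between the slots is the \emph{middle} of $I$. The first tick of $I$ has type $0$ and the last one has type $1$. The other ticks of the left slot have type $-$, and the other ticks of the right slot have type $+$.

All cells of level $1$ are \emph{active}. A cell of level $j+1$ is active if it lies in the middle of an active cell of level $j$. We denote by $\T$ the family of the ticks of active cells. Any two ticks are nested or have disjoint interiors. The ticks in $\T$ have disjoint interiors, and any other tick lies in a tick of $\T$ of lower level.

To a tick $J$ we associate the bump
\[
 u_J(t)=c_N(t-a)^N(a+w-t)^N\ \text{ on }J,\qquad u_J=0\ \text{ elsewhere},
\]
where $c_N$ is such that $\int u_J=w^{2N+1}=\ell^A$.

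We now describe the information carried by a bump. It is a vector $x$ with the following coordinates, where $n'=(m+1)(2n+1)$:
\begin{itemize}
\item[(i)] the \emph{labels} $\ell,c,a,n_2,n_3,n_4,\iota_0,\iota_1,\iota_-,\iota_+$;
\item[(ii)] the coefficients of a polynomial $Q:\R\to\R^n$ of degree at most $m$, a number $\lambda$, and vectors $\alpha,\mu,\bit_0,\ldots,\bit_{A-1}\in\R^{n'}$;
\item[(iii)] one auxiliary variable for each inequality below.
\end{itemize}
We regard $w=\ell^3$, $n_1=\ell^2$, $t_1=a+w/4$, and $t_2=a+3w/4$ as polynomials in $x$. The \emph{labels of a tick} $J$ are its numbers $\ell,c,a$, the numbers $n_2=pw$, $n_3=iw$, and $n_4=p'w$, where $p'$ is the integer nearest to $q\xi$, and the indicators $\iota$ of its type. For these labels, $n_1,\ldots,n_4$ are integer multiples of $w$. The \emph{rules} are
\begin{gather}
 0\leq\ell\leq\ell_1,\quad(\xi\ell^2-n_4)^2\leq4\ell^{12},\quad\ell^2c=n_2,\quad a=c+n_3,\label{R1}\\
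 \begin{gathered}
 \iota^2=\iota\ \text{ for each indicator},\quad \iota_0+\iota_1+\iota_-+\iota_+=1,\\
 \iota_0n_3=0,\quad \iota_-(n_3-w)(\ell^2-w-n_3)\geq0,\\
 \iota_1(n_3-\ell+w)=0,\quad\iota_+(n_3-\ell+\ell^2)(\ell-2w-n_3)\geq0,
 \end{gathered}\label{R2}\\
 \bit^2=\bit\ \text{ for each entry $\bit$ of $\bit_0,\ldots,\bit_{A-1}$},\quad\lambda(1+|Q(c)|^2)=1 .\label{R3}
\end{gather}
An inequality $F\geq0$ stands for the equation saying that $F$ is the square of its auxiliary variable. The labels of any tick satisfy \eqref{R1} and \eqref{R2}. We say that $x$ is \emph{admissible for} $J$ if it has the labels of $J$, satisfies the rules, and has all coordinates in $[-1,1]$.

Fix an integer $D$, depending only on $n$, that bounds the degree in $x$ of all the polynomials placed between brackets $\br{\,\cdot\,}$ below. Let $\Lambda$ be the number of monomials $x^\beta$ with $|\beta|\leq D$. For an admissible $x$, let $d(x)\in\R^{\Lambda+1}$ be the list of these monomials, completed by a nonnegative entry so that $|d(x)|^2=\Lambda$. On a tick $J$ we define the complex functions
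\[
 E_h(t)=\exp\Big(\frac{4\pi\mathrm i\,n_h(t-t_1)}{w^2}\Big),\qquad
 \Gamma_h(t)=\frac{E_h(t)-1}{(t-t_1)(t-t_2)},\qquad h=1,\ldots,4 .
\]
Since $n_h/w\in\Z$, we have $E_h(t_1)=E_h(t_2)=1$. Thus $\Gamma_h$ is a second divided difference of $E_h$, and $|\Gamma_h^{(i)}|\leq Cw^{-4-2i}$ for $i\leq N$. A \emph{signal} is a function
\[
 z=\sum_{J\in\T}u_J\cdot(d_J,E_1,\ldots,E_4,\Gamma_1,\ldots,\Gamma_4),\qquad d_J\in\R^{\Lambda+1},\ |d_J|^2=\Lambda .
\]
This fixes the rank $r=n+\Lambda+19$. On $J$ we have
\begin{equation}\label{zbound}
 |z|^2\leq Cu_J,\qquad |z^{(i)}|\leq Cw^{2N-4-2i}\quad\text{for }i\leq2m+2 .
\end{equation}
Hence $\|z\|_{C^{2m+2}}\leq C$. Moreover, \emph{the functions $|z^{(i)}|$ are the same for all signals}. A signal is \emph{admissible} if $d_J=d(x_J)$, with $x_J$ admissible for $J$, for all $J\in\T$.

We denote by $(\sd,\se_1,\ldots,\se_4,\sff_1,\ldots,\sff_4)$ the coordinates in the target space of the signals, and by $u$ the entry of $\sd$ corresponding to $\beta=0$. For a polynomial $F=\sum_\beta F_\beta(t)x^\beta$, we let
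\[
 \br F=\sum_\beta F_\beta(t)\,\sd_\beta .
\]
Along an admissible signal, $\br F=u_J(t)F(t,x_J)$ on $J$. Therefore admissible signals solve the system
\begin{equation}\label{system}
\begin{gathered}
 |\sd|^2=\Lambda u^2,\qquad u\,\sd'=u'\sd,\qquad u\,\sd_{\beta+\beta'}=\sd_\beta\sd_{\beta'}\quad(|\beta+\beta'|\leq D),\\
 u^2=\br{c_N(t-a)^N(a+w-t)^N},\qquad\br F=0\ \text{ for each rule }F=0,\\
 \br{w^2}(u\se_h'-u'\se_h)=4\pi\mathrm i\br{n_h}u\se_h,\qquad u(\se_h-u)=\br{(t-t_1)(t-t_2)}\sff_h .
\end{gathered}
\end{equation}
The equations have degree at most $3$ in the unknowns. For this reason, the exponent in the next statement does not depend on $m$ or $n$.

\begin{prop}\label{stable}
Let $z$ be an admissible signal, and let $\delta>0$ be small in terms of $n$. Let $\zeta$ be a function on $[0,1]$ such that $\|\zeta\|_{C^2}\leq C$ and $|\zeta(0)|,|\zeta(1)|\leq\delta$. Assume that $\zeta$ solves \eqref{system} up to an error at most $\delta$ at each point, and that the integrals of $u$ and of $|\cdot|^2$ along $\zeta$ and along $z$ differ by at most $\delta$. Let $\Delta=\delta^{1/60}$. Then there are a signal $\wt z$, with vectors $\wt d_J$, and points $\wt x_J$, $J\in\T$, such that:
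\begin{itemize}
\item[(i)] $|\zeta-\wt z|\leq C\Delta$ on $[0,1]$;
\item[(ii)] $\wt x_J$ has the labels of $J$, satisfies \eqref{R3} up to $O(\Delta)$, and $|\wt x_J|\leq C$;
\item[(iii)] $\wt d_{J,\beta}=\wt x_J^{\,\beta}+O(\Delta)$ for $|\beta|\leq D$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\theta=\delta^{1/20}$. In this proof, $u,\sd,\se_h,\sff_h$ are the components of $\zeta$.

\emph{Step 1.} Let $W$ be a connected component of $\{|u|>\theta\}$. At both ends of $W$ we have $|u|=\theta$. By the first line of \eqref{system}, the vector $\sd/u$ is constant on $W$, and has squared norm $\Lambda$, up to $O(\theta^{18})$. Let $x$ consist of its entries of degree one at some point of $W$. Then $|x|\leq C$, and on $W$ we have $\sd_\beta/u=x^\beta+O(\theta^{18})$. Hence $x$ satisfies the rules up to $O(\theta^{18})$, and
\begin{equation}\label{ushape}
 u=c_N(t-a)^N(a+w-t)^N+O(\theta^{18})\quad\text{on }W .
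\end{equation}

We call $W$ \emph{large} if $\max_W|u|\geq10(4/3)^N\theta$. In this case the polynomial in \eqref{ushape} has a local maximum in $W$, which must be at $a+w/2$. It follows that $|w|^{2N}\geq\theta/C$. By \eqref{R1}, we get
\[
 w>0,\qquad w^{-10}\leq C/\theta .
\]
At $t_1$ and $t_2$ the polynomial equals $(3/4)^N$ times its local maximum, so $t_1,t_2\in W$.

\emph{Step 2.} Let $W$ be large and let $V=\se_h/u$. We have $|V|\leq C\theta^{-1}$, $|V'|\leq C\theta^{-2}$, and $|\sff_h/u|\leq C\theta^{-1}$. The last line of \eqref{system} gives, on $W$,
\begin{equation}\label{osc}
 V'-\frac{4\pi\mathrm i\,n_h}{w^2}V=O(\theta^{15}),\qquad
 V-1-(t-t_1)(t-t_2)\frac{\sff_h}{u}=O(\theta^{17}).
\end{equation}
Thus $V(t_1)$ and $V(t_2)$ equal $1$ up to $O(\theta^{17})$, and $n_h/w$ is within $O(\theta^{15})$ of an integer. Call these integers $q,p,i,p'$, for $h=1,\ldots,4$. Up to $O(\theta^{14})$, we have $\ell=1/q$, $c=p/q$, $a=p/q+i/q^3$, and each indicator is $0$ or $1$.

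The errors are much smaller than $w^4$. Hence \eqref{R1} gives $q\geq q_1$ and $|q\xi-p'|\leq3q^{-3}$, and \eqref{R2} gives that $i$ lies in the range prescribed by the indicators. By Lemma \ref{levels}, and since $a+w/2\in(0,1)$, the labels of $x$ are within $O(\theta^{14})$ of the labels of a tick $J=J(W)$. We replace them by the labels of $J$. From \eqref{ushape} and \eqref{osc} we obtain
\[
 \{u_J\geq3\theta\}\subset W\subset J,\qquad u=u_J+O(\theta^{14}),\qquad\se_h/u=E_h+O(\theta^{13})
\]
on $W$. Moreover, $\sff_h/u=\Gamma_h+O(\theta^{11})$ at the points of $W$ at distance at least $\theta$ from $t_1$ and $t_2$.

\emph{Step 3.} Distinct large components $W,W'$ give ticks $J,J'$ with disjoint interiors. Otherwise, say, $J'\subset J$. At the midpoint of $J'$ we would then have $u_J\geq u_{J'}\geq3\theta$, and this point would lie in $W\cap W'$.

Let $\T'$ be the family of the ticks $J(W)$ with $W$ large, and let $m_J=\int u_J$. By Step 2, $\int u=\sum_{\T'}m_J+O(\theta)$. By assumption, $\int u=\sum_\T m_J+O(\theta)$. Each tick of $\T'\setminus\T$ lies in a tick $J\in\T\setminus\T'$ of lower level. If $J$ has length $w$, the ticks of $\T'$ inside it have length at most $w^4$, so their total mass is at most $w^{8N+1}\leq m_J/2$. We conclude that
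\begin{equation}\label{greedy}
 \sum_{J\in\T\setminus\T'}m_J\leq C\theta .
\end{equation}

\emph{Step 4.} If $J=J(W)\in\T\cap\T'$, let $\wt x_J$ be the point $x$ of Step 2, and let $\wt d_J$ be a value of $\sd/u$ on $W$, rescaled to squared norm $\Lambda$. For the other $J\in\T$, we keep the data of $z$. Then (ii) and (iii) hold.

Let $\Omega$ be the union of the large components $W$ with $J(W)\in\T$, each with the $\theta$-neighborhoods of its points $t_1,t_2$ removed. By Step 2, $|\zeta-\wt z|\leq C\theta$ on $\Omega$. By \eqref{zbound} and \eqref{greedy}, the integral of $|\wt z|^2$ over $[0,1]\setminus\Omega$ is $O(\theta)$. Since $|\wt z|=|z|$, we have $\int|\zeta|^2=\int|\wt z|^2+O(\theta)$. Thus the integral of $|\zeta|^2$ over $[0,1]\setminus\Omega$ is $O(\theta)$ as well, and $\int_0^1|\zeta-\wt z|^2\leq C\theta$. The function $\zeta-\wt z$ is $C$-Lipschitz, so it is bounded by $C\theta^{1/3}=C\Delta$.
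\end{proof}

\section{Construction of the curves}\label{s4}

The \emph{nodes} of level $1$ are the end-points of the cells of level $1$. A node of level $j\geq2$ is a common end-point of two active cells of level $j$ lying in the same middle. The \emph{zone} of a node $o$ of level $j$ is the open interval with center $o$ and radius $\sum_{i\geq j}\ell_i^2$. Within $[0,1]$, each half of the zone is a chain of adjacent slots, one for each level $i\geq j$. The zones are disjoint, and each slot of an active cell lies in one of them. We let
\[
 U_o=(o-3\ell_j^2,o+3\ell_j^2),\qquad U=\bigcup_oU_o ,
\]
so that $|U|\leq24\ell_1$. The intervals $U_o$ of a given level $j$ are disjoint. They do not meet the zones of lower level, because these enter the middle of an active cell of level $j-1$ only by less than $2\ell_j^2$ from either end.

Consider the rational map from $\R^n$ to the unit sphere of $\R^{n+1}$
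\[
 \nu(Q)=\frac{(2Q,\,1-|Q|^2)}{1+|Q|^2}.
\]
Its first $n$ components define a diffeomorphism $\nu_0$ of the open unit ball.

\begin{lemma}\label{lusin}
There is $c_0>0$, depending only on $n$, with the following property. If $v:\R\to\R^n$ satisfies $\|v\|_{C^{m+1}}\leq c_0$, then there is $Q_*:\R\to\R^n$ with $\|Q_*\|_{C^m}\leq C$ such that:
\begin{itemize}
\item[(i)] on each zone, $Q_*$ is a polynomial of degree at most $m$ with coefficients in $[-1,1]$;
\item[(ii)] $\int_t^{t'}\big(\nu_0(Q_*)-v\big)=0$ for all $t,t'\notin U$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a smooth function $\chi$ supported in $(-2,2)$ and equal to $1$ on $[-3/2,3/2]$, and a smooth function $\psi$ supported in $(2,3)$ with integral $1$. Let $v_0=v$. Assume that $v_{j-1}$ is defined, with $C^m$ norm at most $2c_0$, and let $K_{j-1}=1+\|v_{j-1}\|_{C^{m+1}}$.

For a node $o$ of level $j$, let $Q_o$ be the Taylor polynomial of degree $m$ of $\nu_0^{-1}(v_{j-1})$ at $o$. If $c_0$ is small, its coefficients lie in $[-1,1]$ and $|Q_o|<1$ on $U_o$. The function $f_o=\nu_0(Q_o)-v_{j-1}$ vanishes at $o$ together with its first $m$ derivatives. Hence $|f_o^{(i)}|\leq CK_{j-1}\ell_j^{2(m+1-i)}$ on $U_o$ for $i\leq m+1$. We let
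\[
 v_j=v_{j-1}+\sum_o\Big(\chi\Big(\frac{t-o}{\ell_j^2}\Big)f_o-c_o\,\psi\Big(\frac{t-o}{\ell_j^2}\Big)\Big),
\]
where $c_o\in\R^n$ is chosen so that each term has integral zero. Then $|c_o|\leq CK_{j-1}\ell_j^{2(m+1)}$, so that
\[
 K_j\leq CK_{j-1},\qquad\|v_j-v_{j-1}\|_{C^m}\leq C^j\ell_j^2 .
\]
For large $q_1$ the sum of the last quantities is less than $c_0$. So the induction continues and $v_j$ converges in $C^m$ to some $v_\infty$. We let $Q_*=\nu_0^{-1}(v_\infty)$. On the zone of $o$ we have $Q_*=Q_o$, because later steps do not affect this zone. Claim (ii) holds because each correction has integral zero and is supported in an interval contained in $U$.
\end{proof}

We fix $v$ and $Q_*$ as in Lemma \ref{lusin}, and we let
\begin{equation}\label{defy}
 \rho=\ell_1^\kappa,\qquad y(t)=\rho\int_0^t\nu(Q_*).
\end{equation}
For any signal $z$, the model curve \eqref{model} has speed
\begin{equation}\label{speed}
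 \sigma=\big(1+\rho^2+|z^{(m+1)}|^2\big)^{1/2}.
\end{equation}
This function depends neither on $v$ nor on the signal. By \eqref{zbound} we have $|z^{(m+1)}|\leq\rho$, and so $L\leq1+\rho^2$.

We next define four polynomial forms. Brackets are now evaluated at $t=X$ and at the point $Z_0$, and the coefficients of the polynomial inside a bracket may be functionals.

The first two forms concern the motion in the zones. Let $\varpi=(\iota_1-\iota_0)(1-\ell^{3A})$, let $Q_0$ be the polynomial giving $Q_*$ on the zone of $0$, and let
\[
 H=\ell_1^A+\int_0^\cdot\br\varpi\,dX,\qquad R=\ell_1^AQ_0+\int_0^\cdot\br{\varpi Q}\,dX .
\]
Here $Q$ and $R$ are vectors of coefficients of polynomials, and we write $R[X]$ for the value of the polynomial $R$ at $X$. We let
\begin{align*}
 \omega_1&=\big(\br1R-H\br Q\big)\,dX,\\
 \omega_2&=\big(H^2+|R[X]|^2\big)\,dY-\rho\,\big(2HR[X],\,H^2-|R[X]|^2\big)\,dX .
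\end{align*}

Along the model curve of any admissible signal, $H$ is one and the same function $h(t)$, which we extend by constants outside $[0,1]$. It decreases by $\ell_j^A-\ell_{j+1}^A$ on the first tick of an active cell of level $j$, and it increases by the same amount on the last one. By induction, $h=\ell_j^A$ at the ends of such a cell, and $h=\ell_{j+1}^A$ on its ticks of type $\pm$. A point of $[0,1]$ outside the zones lies in active cells of all levels, so $h$ vanishes there. We will need the estimates
\begin{equation}\label{hbound}
 h\geq\ell_j^{4A},\qquad|h^{(i)}|\leq C\ell_j^{-24i}h\quad(i\leq m)
\end{equation}
on the ticks of $\T$ of level at most $j$. The first is clear, and the second is trivial on ticks of type $\pm$. On a tick of type $0$ or $1$ and length $w$, let $e$ be the distance from the end where $h$ is smaller. Then $h\geq w^Ne^{N+1}/C$ and $|h^{(i)}|\leq Cw^Ne^{N+1-i}$ for $i\geq1$. Hence $|h^{(i)}|\leq Ch^{1-i/(N+1)}$, and we conclude because $4A\leq24(N+1)$.

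The other two forms compare the slots of a cell. Let $T$ be the Taylor polynomial of degree $m$ at $c$ of the function $\rho\,\nu(Q(t))$. Writing $\lambda$ for $1/(1+|Q(c)|^2)$, we regard $T$ as a polynomial in $(t,x)$. Let $M_i=\int_0^\cdot X^i\,dY$ and
\[
 \Theta=\Big(\ell^iQ^{(i)}(c),\ M_i-\int_c^t\tau^i\,T(\tau)\,d\tau\Big)_{0\leq i\leq m}\in\R^{n'} .
\]
We define
\begin{gather*}
 S=\big(\tfrac12,\ldots,\tfrac12\big)+\int_0^\cdot\br{\iota_0\alpha}\,dX,\\
 F_\pm=\Big\langle\iota_\pm\Big(S-\ell^{A+1}\Theta-\ell^{A+m}\mu-(1-\ell)\sum_{i=0}^{A-1}\ell^{A-1-i}\,\bit_i\Big)\Big\rangle,\\
 W_\pm=\int_0^\cdot F_\pm\,dX,\qquad\omega_\pm=\br{\iota_0+\iota_1}W_\pm\,dX .
\end{gather*}

The meaning of $F_\pm$ is as follows. For an active cell $I$, let $u_I^\pm$ be the sum of the bumps of its $q-1$ ticks of type $\pm$, divided by $(q-1)\ell^A$. This function has integral $1$. Suppose that the vectors $\bit_i$ have entries in $\{0,1\}$ on these ticks, and let $k_i$ be the sum of the $q-1$ vectors $\bit_i$. Then the average, with weight $u_I^\pm$, of the last term of $F_\pm$ is
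\begin{equation}\label{digits}
 \frac{1-\ell}{q-1}\sum_i\ell^{A-1-i}k_i=\ell^A\sum_iq^ik_i .
\end{equation}
This is $\ell^A$ times an arbitrary vector with entries in $\{0,\ldots,q^A-1\}$. So $F_\pm$ compares the average of $\ell\Theta$ with the fractional part of $\ell^{-A}S$.

\begin{lemma}\label{vanish}
There is an admissible signal $z$ such that $\omega_1,\omega_2,\omega_-,\omega_+$ vanish along the model curve defined by $z$ and \eqref{defy}.
\end{lemma}

\begin{proof}
On each tick, let $Q$ be the polynomial giving $Q_*$ on its zone. This determines $\lambda$. Since $h$ vanishes at the ends of the zones, we have $R=hQ$ on each zone and $R=0$ elsewhere. Thus $\omega_1$ and $\omega_2$ vanish.

Let $I$ be an active cell, let $Q^-$ and $Q^+$ be the polynomials of its slots, and let $\Theta^\pm=\int u_I^\pm\Theta\,dt$. Each of $Q^\pm$ agrees with $Q_*$ on a subinterval of $I$. Therefore $|(Q^\pm-Q_*)^{(i)}|\leq C\ell^{m-i}$ on $I$ for $i\leq m$, and the two polynomials $T$ equal $y'+O(\ell^m)$ on $I$. It follows that
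\[
 \Theta^\pm=\big(\ell^iQ_*^{(i)}(c),\,M_i(c)\big)_i+O(\ell^m).
\]
In particular, $|\Theta^\pm|\leq C$ and $|\Theta^+-\Theta^-|\leq C\ell^m$.

A tick of type $0$ adds $\ell^A\alpha$ to $S$. Let $S_j$ be defined like $S$, using only the ticks of level at most $j$. It is constant on each active cell $I$ of level $j$ after its first tick. Proceeding by induction on $j$, and from left to right, we choose $\alpha\in[0,1)^{n'}$ on this tick so that the constant lies in $\ell^A(\Z^{n'}+\ell\Theta^-)$.

The entries of $S$ then stay in $[1/4,3/4]$, and
\[
 |S-S_j|\leq C\sum_{i>j}q_i\ell_i^A\leq C\ell_j^{4A-4}.
\]
The function $S$ has a constant value $S^\pm$ on the ticks of type $\pm$ of $I$, and $\ell^{-A}S^\pm-\ell\Theta^\pm$ is within $C\ell^{m+1}$ of $\Z^{n'}$. So we can write
\[
 S^\pm=\ell^A\big(k^\pm+\ell\Theta^\pm+\ell^m\mu^\pm\big),
\]
where $k^\pm$ has entries in $\{0,\ldots,q^A-1\}$ and $\mu^\pm\in[-1,1]^{n'}$. On these ticks we let $\mu=\mu^\pm$, and we choose the vectors $\bit_i$ so that \eqref{digits} equals $\ell^Ak^\pm$. The unspecified coordinates in (ii) of Section \ref{s3} are set to $0$, and the auxiliary ones are chosen to satisfy the rules.

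Now the integral of $F_\pm$ over each slot is zero, and $F_\pm=0$ on the ticks of type $0$ and $1$. Hence $W_\pm=0$ on the ticks of type $0$ and $1$, and $\omega_\pm$ vanishes.
\end{proof}

\section{Proof of minimality}\label{s5}

\begin{teo}\label{minimal}
If $q_1$ is large in terms of $n$, the lift to $G$ of the model curve in Lemma \ref{vanish} is a length minimizer.
\end{teo}

\begin{proof}
Let $\eta$ be a competitor. From $1=\int\dot X\,d\tau\leq L'-B/2$ we get $B\leq2\rho^2\leq\rho$. Let $b>0$ be any number with $B\leq b\leq\rho$. We claim that
\begin{equation}\label{goal}
 L'\geq L+B/4-Cb^2 .
\end{equation}
If $B>0$, the choice $b=B$ then gives $L'>L$ for large $q_1$, a contradiction. If $B=0$, letting $b\to0$ gives $L'\geq L$. So it is enough to prove \eqref{goal}.

Let $j$ be the level such that $\ell_{j+1}^\kappa<b\leq\ell_j^\kappa$. From now on, $\ell=\ell_j$, $q=q_j$, and $\Delta=b^{m/240}$. Since $A\leq25m$ and $8\kappa\leq m-2$, we have
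\begin{equation}\label{exponents}
 \Delta\ell^{-20A}\leq b^{m/480}\leq\min\{b^2,\ell^m\},\qquad b^m\ell^{-250m}\leq\Delta,\qquad\ell^{m-2}\leq b^2 .
\end{equation}

\emph{Step 1: the signal of the competitor.} Let $\zeta$ be given by Lemma \ref{smooth}. We apply \eqref{moments} to $u$, to $|\cdot|^2$, and to the squares of the equations \eqref{system}. A $C$-Lipschitz function whose square has integral $O(b^{m-2})$ is $O(b^{(m-2)/3})$. Thus Proposition \ref{stable} applies with $\delta=b^{m/4}$. We obtain a signal $\wt z$ and points $\wt x_J$ such that
\begin{equation}\label{close}
 |Z_0-\wt z(X)|\leq C\Delta\quad\text{on }[0,L'].
\end{equation}
Consequently, for each bracket in Section \ref{s4},
\[
 \br F=u_J(X)F(X,\wt x_J)+O(\Delta)\quad\text{when }X\in J\in\T,
\]
and $\br F=O(\Delta)$ when $X$ lies in no tick of $\T$. Integrating,
\[
 H=h(X)+O(\Delta),\qquad R=\wt R(X)+O(\Delta),\qquad S=\wt S(X)+O(\Delta).
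\]
Here $\wt R'=h'\wt Q_J$ and $\wt S'=u_J\iota_0\wt\alpha_J$ on $J$, where $\wt Q_J$ and $\wt\alpha_J$ are the entries of $\wt x_J$, and both derivatives vanish outside the ticks.

For each $J\in\T$ of level at most $j$, fix a function $\varphi_J\geq0$ supported in the middle half of $J$, equal to $1$ on its middle third, and with $\|\varphi_J\|_{C^m}\leq C\ell^{-3m}$. Then $\int\varphi_Ju_J\geq\ell^A/C$. By Lemma \ref{weak} and \eqref{exponents},
\begin{equation}\label{test}
 \int\varphi_J(X)\,\omega=O(\Delta)\qquad\text{for }\omega=\omega_1,\omega_-,\omega_+ .
\end{equation}

\emph{Step 2: the zones.} Let $E$ be the closed set obtained from $[-1,2]$ by removing the interiors of the middles of the active cells of level $j$. Each component of $E$ consists of at most $4q$ consecutive ticks of $\T$ of level at most $j$, possibly together with $[-1,0]$ or $[1,2]$.

On such a tick $J$, the function $\wt R-h\wt Q_J$ is constant. By \eqref{test} for $\omega_1$, it is $O(\Delta\ell^{-A})$. The functions $\wt R$ and $h$ are continuous, and $h\geq\ell^{4A}$ on $E$. Thus the polynomials $\wt Q_J$ of adjacent ticks differ by $O(\Delta\ell^{-5A})$. On each component of $E$, let $\wt Q$ be one of its polynomials $\wt Q_J$. All the others differ from it by $O(\Delta\ell^{-6A})$, and
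\begin{equation}\label{zones}
 R[X]=h(X)\wt Q(X)+O(\Delta\ell^{-6A})\quad\text{when }X\in E .
\end{equation}

\emph{Step 3: the two slots of a cell.} Let $I=[c,c+\ell]$ be an active cell of level $j$, and let $Q^-$ and $Q^+$ be the polynomials giving $\wt Q$ on its slots. Let $J_0$ and $J_1$ be its first and last ticks. For $i=0,1$, let $\tau_i$ be a time at which $X$ is the midpoint of $J_i$.

We have $B<\ell^3/4$. By \eqref{back}, between any two times at which $X$ is in the middle half of $J_i$, it stays in $J_i$. There $F_\pm=O(\Delta)$, and so $W_\pm=W_\pm(\tau_i)+O(\Delta)$. From \eqref{test} we get $W_\pm(\tau_i)=O(\Delta\ell^{-A})$. Hence
\[
 \int_{\tau_0}^{\tau_1}F_\pm\,dX=O(\Delta\ell^{-A}).
\]
Again by \eqref{back}, we have $\tau_0<\tau_1$, the function $X$ stays in $I$ on $[\tau_0,\tau_1]$, and outside this interval it avoids the ticks of type $\pm$ of $I$. The ticks of level greater than $j$ contribute $O(\ell^{24N})$ to the integral, because this bounds their bumps.

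Let $S^\pm$ be the constant value of $\wt S$ on the ticks of type $\pm$ of $I$. Let $\Theta^\pm=\int u_I^\pm(X)\,\Theta\,dX$, where $\Theta$ is computed with $Q=Q^\pm$ and with the corresponding exact value of $\lambda$. We divide the last integral by $(q-1)\ell^{2A}$. Using \eqref{digits}, Proposition \ref{stable}(ii), Step 2, \eqref{exponents}, and $24N-2A\geq m$, we find
\[
 \ell^{-A}S^\pm-\ell\Theta^\pm\in\Z^{n'}+O(\ell^m).
\]
Only ticks of level greater than $j$ change $\wt S$ between the two slots, so $|S^+-S^-|\leq C\ell^{4A-4}$. Therefore $\ell(\Theta^+-\Theta^-)\in\Z^{n'}+O(\ell^m)$.

Let $\chi_I(t)=\int_0^t(u_I^--u_I^+)$. This function is supported in $I$, takes values in $[0,1]$, and equals $1$ on the middle of $I$. Integrating by parts,
\begin{equation}\label{parts}
 \int(u_I^+-u_I^-)(X)\,M_i\,dX=\int\chi_I(X)X^i\,dY .
\end{equation}
In particular $|\Theta^+-\Theta^-|\leq C$. So, for large $q_1$, the integer vector nearest to $\ell(\Theta^+-\Theta^-)$ is $0$, and
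\begin{equation}\label{compare}
 |\Theta^+-\Theta^-|\leq C\ell^{m-1}.
\end{equation}

The first group of components in \eqref{compare} gives $|(Q^+-Q^-)^{(i)}|\leq C\ell^{m-1-i}$ on $I$, for $i\leq m$. On the middle of $I$, we let $\wt Q=Q^-+\vartheta\,(Q^+-Q^-)$, where $\vartheta$ is a fixed smooth step from $0$ to $1$, rescaled to this interval. Now $\wt Q$ is a smooth function on $[-1,2]$, with $\|\wt Q\|_{C^{m-1}}\leq C$ and $\|\wt Q\|_{C^m}\leq C/\ell$. We let
\[
 \wt v=\rho\,\nu(\wt Q),\qquad\omega_0=dY-\wt v(X)\,dX .
\]
Notice that $|\wt v|=\rho$. The Taylor polynomials $T$ associated with $Q^\pm$ are both equal to $\wt v+O(\ell^{m-1})$ on $I$. Thus the second group of components in \eqref{compare}, together with \eqref{parts}, gives
\begin{equation}\label{cellmom}
 \Big|\int\chi_I(X)X^i\,\omega_0\Big|\leq C\ell^{m-1},\qquad i=0,\ldots,m .
\end{equation}

\emph{Step 4: calibration.} We apply Lemma \ref{calib} with $\bp=(\wt v,\wt z^{(m+1)})$. Since $|\wt v|=\rho$ and $|\wt z^{(m+1)}|=|z^{(m+1)}|$, the function $\sigma$ in the lemma is exactly \eqref{speed}, and its integral is $L$. Letting $\varphi=\wt v/\sigma$ and $\phi=\wt z^{(m+1)}/\sigma$, we obtain
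\begin{equation}\label{final}
 L'\geq L+\frac B4+\int\varphi(X)\cdot\omega_0+\int\phi(X)\cdot\big(dZ_m-\wt z^{(m+1)}(X)\,dX\big).
\end{equation}

The functions $D_i=Z_i-\wt z^{(i)}(X)$ vanish at $0$ and $L'$ for $i\leq m$, and $dD_i=D_{i+1}\,dX$ for $i<m$. After $m+1$ integrations by parts, the last integral in \eqref{final} becomes $\pm\int\phi^{(m+1)}(X)\cdot D_0\,dX$. By \eqref{zbound} and \eqref{close}, this is $O(\Delta)$.

It remains to estimate the first integral. We have $\|\varphi\|_{C^{m-1}}\leq C$. Let $\varphi_I$ be the Taylor polynomial of degree $m-2$ of $\varphi$ at the left end of $I$. We write
\[
 \varphi=\sum_I\chi_I\varphi_I+\sum_I\chi_I(\varphi-\varphi_I)+\Big(1-\sum_I\chi_I\Big)\varphi ,
\]
where $I$ ranges over the active cells of level $j$. There are at most $q$ of them, so the first term contributes $O(\ell^{m-2})$, by \eqref{cellmom}. The second term is uniformly $O(\ell^{m-1})$.

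The third term is supported in $E$. We write it as $h^2(1+|\wt Q|^2)\,\psi$, with $\psi$ supported in $E$. By \eqref{hbound} and $|\chi_I^{(i)}|\leq C\ell^{-3i}$, we have
\[
 |\psi|\leq C\ell^{-8A},\qquad\|\psi\|_{C^m}\leq C\ell^{-8A-24m}\leq C\ell^{-250m}.
\]
By \eqref{zones}, when $X\in E$ the forms $\omega_2$ and $h(X)^2(1+|\wt Q(X)|^2)\,\omega_0$ differ by $O(\Delta\ell^{-6A})\,d\tau$. Thus the third term contributes
\[
 \int\psi(X)\cdot\omega_2+O(\Delta\ell^{-14A})=O(b^m\ell^{-250m})+O(\Delta\ell^{-14A}),
\]
by Lemma \ref{weak}. By \eqref{exponents}, all these errors are $O(b^2)$. This proves \eqref{goal}.
\end{proof}

\section{Prescribed projections and nonsmooth traces}\label{s6}

\begin{proof}[Proof of Theorem \ref{main}]
Let $k=m+2$. Let $G$ have the rank fixed in Section \ref{s3} and the step fixed in Section \ref{s2}; both depend only on $n$. Let $\pi$ be given by the first $n$ coordinates of $Y$.

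Given $\varepsilon$, choose $q_1$ so large that Theorem \ref{minimal} holds and $48\ell_1<\varepsilon$. The speed \eqref{speed} is of class $C^{m+1}$ and depends only on $n$ and $q_1$. Hence
\[
 \Phi(t)=\frac1L\int_0^t\sigma
\]
is a $C^k$ diffeomorphism of $[0,1]$ with $\Phi'\leq2$, and it is fixed before the choice of $v$.

Extend $f=g\circ\Phi$ to a compactly supported $C^k$ function on $\R$. Choose $K>0$ so large that $v=f'/(K\rho)$ satisfies $\|v\|_{C^{m+1}}\leq c_0$. Let $\gamma_0$ be the minimizer given by Theorem \ref{minimal} for this $v$. By \eqref{defy} and Lemma \ref{lusin}(ii), the function $K\pi(\gamma_0)-f$ is constant on $[0,1]\setminus U$.

Dilations and left translations preserve minimality. Applying the dilation of ratio $K$ and a suitable left translation, we obtain a minimizer $\gamma_1$ such that $\pi(\gamma_1)=f$ on $[0,1]\setminus U$. The curve $\gamma=\gamma_1\circ\Phi^{-1}$ has constant speed, and $\pi(\gamma)=g$ outside $\Phi(U\cap[0,1])$. This set has measure at most $48\ell_1<\varepsilon$.
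\end{proof}

\begin{proof}[Proof of Theorem \ref{unrect}]
There is a continuous function on $[0,1]$ that is nowhere approximately differentiable \cite{J}. Let $g_0$ be a $k$-fold primitive of it. If $g_0$ agreed with a smooth function on a set of positive measure, then so would $g_0^{(k)}$, which is impossible.

Let $\gamma$ be given by Theorem \ref{main} for $n=2$ and $g(t)=(t,g_0(t))$. Let $c:\R\to G$ be a $C^\infty$ curve and write $\pi(c)=(c^1,c^2)$. The critical values of $c^1$ form a null set. Over the regular points of $c^1$, the trace of $\pi(c)$ is a countable union of graphs of smooth functions. Hence the set of those $t$ for which $g(t)\in\pi(c(\R))$ has measure zero. It follows that, up to a null set, the times at which $\gamma$ lies on one of the curves $c_i$ satisfy $\pi(\gamma(t))\neq g(t)$.
\end{proof}

\end{document}
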